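# Markov solutions and exponential mixing for the 3D stochastic Navier–Stokes equations with state-dependent white noise supported in a small ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Navier–Stokes equations in a bounded three-dimensional domain with no-slip boundary conditions. The random force is white in time, depends on the state, and may vanish outside an arbitrarily small ball. We construct a family of martingale solutions, indexed by all initial data of finite energy, that is Markov at every time. Its transition probabilities are continuous in total variation, for the $L^2$ norm, at every $H^1$ initial datum. If the deterministic force acts only where the noise acts, they converge exponentially in total variation to a unique invariant measure. Earlier three-dimensional results required noise in all, or all but finitely many, modes. The proof also gives exponential mixing in two dimensions under physically localized white noise, which was an open problem.

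## 1. Results

### 1.1 Setting

Let $\mathcal O\subset\mathbb R^n$, $n\in\{2,3\}$, be bounded, connected and smooth. The main case is $n=3$. Write $L^2=L^2(\mathcal O;\mathbb R^n)$, with norm $|\cdot|$. Let $\mathsf P$ be the Leray projection and $H=\mathsf PL^2$. Let $A=-\mathsf P\Delta$ be the Dirichlet Stokes operator, with first eigenvalue $\lambda_1$. Put
$$H_s=D(A^s),\qquad |u|_s=|A^su|,\qquad V=H_{1/2},\qquad \|u\|=|u|_{1/2},\qquad E=H_{3/8}\subset L^4 .$$
The ball $E_r=\{\|x\|_E\le r\}$ is compact in $H$. Let $B(u,v)=\mathsf P(u\cdot\nabla)v$ and $B(u)=B(u,u)$.

Fix $\chi\in L^\infty(\mathcal O)$ with $|\chi|\ge1$ on some open ball $\omega\Subset\mathcal O$. The function $\chi$ may vanish everywhere else. Put $Jh=\mathsf P(\chi h)$. For $f\in H$ and a cylindrical Wiener process $W$ on a separable Hilbert space $U$, consider
$$dX+(AX+B(X))\,dt=f\,dt+\Phi(X)\,dW,\qquad \Phi(x)=JG(x). \tag{1}$$
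Thus the physical random force is $\chi G(X)\dot W$. Any positive viscosity reduces to (1) by scaling. With $\mathcal L_2$ denoting Hilbert–Schmidt operators, we assume:

* **(A1)** $G:H\to\mathcal L_2(U,L^2)$ is bounded and Lipschitz.
* **(A2)** $\sup_{x\in H}\|\Phi(x)\|_{\mathcal L_2(U,W^{1,2})}<\infty$.
* **(A3)** For some $\theta\in(0,1)$ and $C$, we have $|\chi\varphi|\le C|\Phi(x)^*\varphi|_U^{\theta}\,\|\varphi\|^{1-\theta}$ for all $x\in H$ and $\varphi\in V$.

**Example 1 (localized noise).** Let $\chi=1_\omega$. Let $(e_j)$ be an orthonormal basis of $L^2(\omega;\mathbb R^n)$ consisting of Dirichlet eigenfunctions of $-\Delta$, with eigenvalues $\kappa_j$, extended by zero. Take the force $\sum_jb_j(X)e_j\dot\beta_j$, with independent Brownian motions $\beta_j$, where for some $c,K>0$
$$|b_j(x)|\ge cj^{-K},\qquad \sum_j\big(\kappa_j\sup b_j^2+\operatorname{Lip}(b_j)^2\big)<\infty .$$
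Then (A1) is clear, and (A2) holds because $\mathsf P$ is bounded on $W^{1,2}$. Since $W^{1,2}(\omega)\subset D((-\Delta_\omega)^{1/8})$, we have $\sum_j\kappa_j^{1/4}(\varphi,e_j)^2\le C\|\varphi\|^2$. Weyl's law and Hölder's inequality give (A3).

**Example 2 (non-degenerate noise).** Let $\chi\equiv1$, and suppose that $|\Phi(x)^{-1}h|_U\le C|A^rh|$ for some $r>0$, however large. Then $|A^{-r}\varphi|\le C|\Phi(x)^*\varphi|_U$, and (A3) follows by interpolation.

Let $\Omega=C([0,\infty);V')\cap L^2_{loc}([0,\infty);E)$, with canonical process $X$ and natural filtration $(\mathcal F_t)$. A *martingale solution* from $x$ is a probability measure on $\Omega$ with two properties. First, $X_0=x$ and $X\in L^\infty_{loc}(H)\cap L^2_{loc}(V)$ almost surely. Second, for each $\varphi\in H_{3/2}$, the process
$$\langle X_t-x,\varphi\rangle+\int_0^t\langle AX+B(X)-f,\varphi\rangle\,ds \tag{2}$$
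is a martingale with quadratic variation $\int_0^t|\Phi(X)^*\varphi|_U^2\,ds$. We write $\|\nu-\nu'\|_{TV}=\sup_S|\nu(S)-\nu'(S)|$.

### 1.2 The best previous results

**Three dimensions.** Da Prato and Debussche [DD] constructed an ergodic Markov semigroup for non-degenerate additive noise. Debussche and Odasso [DO] constructed a strong Feller Markov family, indexed by $x\in D(A)$, for state-dependent noise. They assume that $\Phi$ is differentiable, that $\operatorname{Tr}(A^{1+g}\Phi\Phi^*)$ is bounded for some $g>0$, and that $|\Phi^{-1}h|\le C|A^rh|$ with $r<3/2$. Odasso [O] proved exponential mixing for non-degenerate noise.

Markov selections exist for general noise, with the Markov property at almost every time [FR, GRZ]. For non-degenerate additive noise on the torus, all selections are strong Feller and exponentially mixing [FR, R1]. Continuity holds in every Sobolev topology of order greater than $1/2$ [R2].

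The most degenerate noises for which we know of a proof of ergodicity are those of Romito–Xu [RX] and Albeverio–Debussche–Xu [ADX]. They force all but finitely many Fourier modes.

**Physically localized noise.** Shirikyan [S] proved mixing in two dimensions for bounded noise, which is not white in time. Liu, Xiang and Zhang treated localized white noise for the 1D Allen–Cahn equation, and recorded the Navier–Stokes case as open [LXZ1]. Liu and Xiang [LX] studied the asymptotic strong Feller property for linear equations and for the parabolic sine-Gordon equation.

The closest result is [LXZ2]. It proves exponential mixing, for $C^1$ observables, for the 2D Navier–Stokes equations with slip boundary conditions and a localized additive Ornstein–Uhlenbeck force. That paper leaves open both direct white forcing and the no-slip condition.

### 1.3 Main theorem

**Theorem.** *Assume (A1)–(A3) and $f\in H$. There is a Borel family $(\mathbb P_x)_{x\in H}$ of martingale solutions of (1) with the following properties, where $P_t(x)$ denotes the law of $X_t$ under $\mathbb P_x$.*

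**(i) Markov property.** *For every $x\in H$, every $t\ge0$ and every Borel set $S\subset\Omega$,*
$$\mathbb P_x(X_{t+\cdot}\in S\mid\mathcal F_t)=\mathbb P_{X_t}(S)\quad\text{a.s.}$$
*For every $t>0$, we have $\mathbb P_x(X_t\in V)=1$ and*
$$\mathbb E_x|X_t|^2+2\,\mathbb E_x\!\int_0^t\|X\|^2ds\le|x|^2+\mathbb E_x\!\int_0^t\big(2(f,X)+\|\Phi(X)\|^2_{\mathcal L_2(U,H)}\big)ds. \tag{3}$$

**(ii) Strong Feller property in the energy norm.** *For all $t,r,\eta>0$ there is $\delta>0$ such that*
$$\|P_t(x)-P_t(y)\|_{TV}\le\eta\qquad\text{whenever } x\in E_r,\ y\in H,\ |x-y|\le\delta .$$
*For every $x\in H$, the map $t\mapsto P_t(x)$ is continuous in total variation on $(0,\infty)$, and $\mathbb E_x|X_t-x|^2\to0$ as $t\to0$.*

**(iii) Exponential mixing.** *Suppose also that $f=\mathsf Pf_0$, where $f_0\in L^2$ vanishes a.e. on $\{\chi=0\}$. Then there is a unique invariant probability measure $\nu$ on $H$. It satisfies $\int\|x\|^2\,\nu(dx)<\infty$, and for some $C,c>0$,*
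$$\|P_t(x)-\nu\|_{TV}\le C(1+|x|^2)e^{-ct},\qquad x\in H,\ t\ge0 .$$

The condition in (iii) holds for $f=0$. When $\chi\equiv1$ it holds for every $f\in H$. No smallness is assumed.

**Corollary.** *If $n=2$, the theorem holds for the usual unique solution of (1), and $x\mapsto P_t(x)$ is continuous in total variation on all of $H$ for every $t>0$.*

The main novelty is that the noise may vanish outside a small ball. To our knowledge this is new even for additive noise, and even for $n=2$. For non-degenerate state-dependent noise, the theorem also removes the restriction $r<3/2$ of [DO], enlarges the state space from $D(A)$ to $H$, and weakens the topology of continuity from $D(A)$ to $L^2$.

We do not claim uniqueness in law for $n=3$, full support of $\nu$, or a result about every Markov selection. Our noise is infinite dimensional, and the noises of [RX, ADX, LXZ2] are not special cases of it. Condition (A1) replaces the derivative hypothesis of [DO]. It is not formally weaker, but it holds in their examples.

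### 1.4 Method

The linearized equation can be steered close to zero by a force $Jh$. This control depends on the future of the reference trajectory, so it cannot be used in Girsanov's theorem. We instead cover the likely trajectories by a finite net and attach a deterministic control to each point of the net. Each control gives an adapted coupling. We combine these couplings using a partition of unity whose logarithms are Lipschitz. A fast feedback cancels the difference between the two diffusion coefficients. The total cost is polynomial in the factor by which the distance shrinks, so infinitely many steps fit into a short time.

Several ingredients come from earlier work:

* Equicontinuity as a route to a Markov limit is from [DD, DO]. Short-time comparison with a truncated equation is from [FR].
* Coupling by a change of measure is standard; see [HMS].
* The use of linearized control and regularized Gramians follows [HM1, S, LX].
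* Section 3 uses the Carleman method of [FI]. See [FGIP, IPY] for related estimates for fluids.
* The shrinking time intervals are in the spirit of [LR].
* The partition of unity is the "exponential mechanism" of [MT].

## 2. Preliminaries

Throughout, $\alpha=9/20$, and $[\zeta]_\beta$ is the $\beta$-Hölder seminorm in time. The symbols $\mathbf P,\mathbf E$ refer to the probability space carrying $W$.

### 2.1 Standard estimates

We have $\langle B(u,v),v\rangle=0$ for $u\in E$ and $v\in V$. Also
$$|B(u,v)|_{2s-5/4}\le C|u|_s|v|_s,\qquad 3/8\le s\le5/8. \tag{4}$$
For $s=3/8$ this follows from $E\subset L^4$. For $s=5/8$ it follows from $W^{5/4,2}\subset L^{12}\cap W^{1,12/5}$. Bilinear interpolation gives the other cases.

We have $\|e^{-tA}\|_{V'\to E}\le t^{-7/8}$. Suppose that on an interval $(0,T]$ with $T\le1$, the norm $\|w\|_E$ is integrable and
$$w(t)=g(t)+\int_0^te^{-(t-s)A}q(s)\,ds,\qquad |q|_{-1/2}\le L\|w\|_E.$$
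The singular Gronwall lemma [He, Lemma 7.1.1] then gives
$$\sup_t t^\gamma\|w(t)\|_E\le C_L\sup_t t^\gamma\|g(t)\|_E,\qquad\gamma\in\{0,3/8\}. \tag{5}$$
The same holds with $L^2(\mathbf P;E)$ norms.

For a Hölder path $\zeta$ with $\zeta(0)=0$, set
$$\mathcal I\zeta(t)=e^{-tA}\zeta(t)+\int_0^tAe^{-(t-s)A}\big(\zeta(t)-\zeta(s)\big)\,ds .$$
Integration by parts shows that $\mathcal I\zeta(t)=\int_0^te^{-(t-s)A}d\zeta(s)$ when $\zeta$ is a semimartingale. The definition gives
$$|\mathcal I\zeta(t)|_{s+\gamma}\le Ct^{\beta-\gamma}[\zeta]_{\beta;H_s},\qquad0\le\gamma<\beta<1. \tag{6}$$

We use two classical facts. First, $H\cap W^{1,2}\subset H_{1/5}$ [FM]. Second, the Stokes semigroup is analytic on $H\cap L^6$, and the domain of its generator embeds in $W^{2,6}$ [G]. The second fact and the Gagliardo–Nirenberg inequality give
$$\|A^je^{-tA}u\|_{C^{1/4}(\bar{\mathcal O})}\le Ct^{-j-3/8}\|u\|_{L^6},\qquad j=0,1,\quad t\le1 .$$
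Since $\alpha>5/8-1/5>3/8$, it follows that for $H$-valued $\zeta$,
$$|\mathcal I\zeta(t)|_{5/8}+\|\mathcal I\zeta(t)\|_{C^{1/4}(\bar{\mathcal O})}\le C[\zeta]_{\alpha;W^{1,2}},\qquad t\le1. \tag{7}$$

**Lemma 1.** *Let $\zeta=\int g\,dW$ take values in a Hilbert space, with $\|g\|_{\mathcal L_2}\le K$ on $[0,T]$. Then $\mathbf P([\zeta]_\alpha>\Theta K)\le C_Te^{-c_T\Theta^2}$ for all $\Theta>0$. The constants are uniform for $T\le1$.*

*Proof.* Itô's formula gives $\|\zeta(t)-\zeta(s)\|_{L^q(\mathbf P)}\le K\sqrt{q|t-s|}$ for $q\ge2$. For $q\ge40$, dyadic chaining yields
$$\|[\zeta]_\alpha\|_{L^q(\mathbf P)}\le C_TK\sqrt q\sum_{j\ge0}2^{j(\alpha+1/q-1/2)}\le C_TK\sqrt q .$$
Apply Markov's inequality with $q$ a small multiple of $\Theta^2$. ∎

### 2.2 Cancelling a rough force

**Lemma 2.** *Let $\mathcal S,\mathcal R$ be bounded operators from Hilbert spaces into $H$, with $\mathcal S\mathcal S^*\le a^2\mathcal R\mathcal R^*+b^2$ for some $a,b>0$. Then $\mathcal T=\mathcal R^*(\mathcal R\mathcal R^*+b^2/a^2)^{-1}\mathcal S$ satisfies, in operator norm, $\|\mathcal T\|\le a$ and $\|\mathcal S-\mathcal R\mathcal T\|\le b$.*

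*Proof.* Let $Q=\mathcal R\mathcal R^*+b^2/a^2$. Then $\|Q^{-1/2}\mathcal S\|\le a$, $\|\mathcal R^*Q^{-1/2}\|\le1$ and $\|Q^{-1/2}\|\le a/b$. Moreover $\mathcal S-\mathcal R\mathcal T=(b/a)^2Q^{-1}\mathcal S$. ∎

By (A3) and Young's inequality, there is $k\ge1$ such that for all $\mu\ge2$,
$$|J^*\varphi|^2\le\mu^{2k}|\Phi(x)^*\varphi|_U^2+\mu^{-2}\|\varphi\|^2 .$$
Apply Lemma 2 with $\mathcal S=A^{-1/2}J$ and $\mathcal R=A^{-1/2}\Phi(x)$. We obtain operators $T_\mu(x):L^2\to U$ with
$$|T_\mu(x)h|_U\le\mu^k|h|,\qquad|Jh-\Phi(x)T_\mu(x)h|_{-1/2}\le\mu^{-1}|h|. \tag{8}$$
The explicit formula shows that $T_\mu$ is Lipschitz in $x\in H$.

**Lemma 3.** *Let $\zeta\in C^\alpha([0,T];L^2)$ with $\zeta(0)=0$, and let $Y\in C([0,T];H)$. Define $\xi,v,\Gamma$ by*
$$\xi(t)=\zeta(t)-\mu\int_0^t\xi\,ds,\qquad v=-\mu T_\mu(Y)\xi,\qquad\Gamma=\mathcal I\Big(J\zeta+\int_0^\cdot\Phi(Y)v\,ds\Big).$$
*Then $\sup|\xi|+\sup\|\Gamma\|_E\le C_T\,\mu^{-1/20}[\zeta]_\alpha$. The constant is uniform for $T\le1$.*

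*Proof.* Extend $\zeta$ by zero to negative times. Then
$$\xi(t)=\mu\int_0^\infty e^{-\mu s}\big(\zeta(t)-\zeta(t-s)\big)\,ds.$$
Hence $\sup|\xi|\le\mu^{-\alpha}[\zeta]_\alpha$ and $[\xi]_\alpha\le2[\zeta]_\alpha$. Treating time increments above and below $1/\mu$ separately gives $[\xi]_{2/5}\le2\mu^{-1/20}[\zeta]_\alpha$. Next,
$$J\zeta+\int_0^\cdot\Phi(Y)v\,ds=J\xi+\int_0^\cdot\mu\big(J-\Phi(Y)T_\mu(Y)\big)\xi\,ds .$$
Apply (6) to $J\xi$, with $\beta=2/5$ and $\gamma=3/8$. By (8), the last integrand has $V'$ norm at most $|\xi|$, so it contributes at most $C_T\sup|\xi|$ to $\|\Gamma\|_E$. ∎

### 2.3 The truncated equation

For real $m\ge1$, put
$$\vartheta_m(u)=\min(1,m^2/\|u\|_E^2),\qquad B_m(u)=\vartheta_m(u)B(u).$$
Thus $B_m$ is $B$ composed with the radial retraction onto $E_m$. It is bounded and Lipschitz from $E$ to $V'$.

Since $\|w\|_E\le|w|^{1/4}\|w\|^{3/4}$, the operator $A+B_m$ is monotone up to a multiple of the identity. It is also coercive and of linear growth. By the variational theory [LiR, Chapter 4], equation (1) with $B_m$ in place of $B$ has a unique solution $X^{m,x}\in C(H)\cap L^2_{loc}(V)$ for each $x\in H$. The solution is unique in law and Markov. Its law $\mathbb P^m_x$ on $\Omega$ depends continuously on $x$. Write $P^m_t$ for its transition kernel.

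Itô's formula gives (3) for $X^{m,x}$, with equality. It also gives the following bounds, uniformly in $m$, for some $K_0>0$ and every $q<\infty$:
$$\mathbf E|X^{m,x}_t|^2\le e^{-\lambda_1t}|x|^2+K_0,\qquad\mathbf E\int_t^{t+1}\|X^{m,x}\|^2ds\le C(1+|x|^2),\qquad\mathbf E\sup_{[0,T]}|X^{m,x}|^q\le C_{q,T,x}. \tag{9}$$
With $\mathcal M=\int\Phi(X)\,dW$, the mild form of the equation is
$$X_t=e^{-tA}x+\int_0^te^{-(t-s)A}\big(f-B_m(X_s)\big)ds+\mathcal I\mathcal M(t). \tag{10}$$
In particular, the paths are continuous in $E$ when $x\in E$.

Given $R\ge2$, $M\ge1$ and $\tau\le1$, let $\mathcal K_\tau$ be the closed set of $a\in C([0,\tau];E)$ such that, for all $s,s'$,
$$\|a(s)\|_E\le R-1,\qquad\|a(s)\|+\|a(s)\|_{C^{1/4}(\bar{\mathcal O})}\le M,\qquad|a(s)-a(s')|_{-1/2}\le M|s-s'|^{1/4}.$$

**Lemma 4.** *Let $r>0$, $R=r+2$ and $0<t\le1$.*

(a) *The quantity $q_r(t)=\sup_{x\in E_r}\mathbf P(\sup_{s\le t}\|X^{m,x}_s\|_E\ge r+1)$ does not depend on $m\ge R$, and it tends to $0$ as $t\to0$. Also, $\sup_{s\le t}|X_s^{m,x}-x|\to0$ in probability as $t\to0$, uniformly in $x\in E_r$ and $m\ge R$.*

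(b) *For $x,y\in H$,*
$$\mathbf E|X^{R,x}_t-X^{R,y}_t|^2+t^{3/4}\,\mathbf E\|X^{R,x}_t-X^{R,y}_t\|_E^2\le C_R|x-y|^2.$$

(c) *For each $\eta>0$ there is $M$ such that, for all $x\in E_r$,*
$$\mathbf P\big(X^{R,x}_{t/2+\cdot}\notin\mathcal K_{t/2}\big)\le q_r(t)+\eta.$$

*Proof.* (a) By pathwise uniqueness, the solutions for different $m\ge R$ agree until their $E$ norm reaches $r+1$. For $m=R$, (10) and (6) give
$$\|X_s-e^{-sA}x\|_E\le C_Rs^{1/8}+Cs^{3/40}[\mathcal M]_\alpha .$$
We also have $\|e^{-sA}x\|_E\le r$ and $|e^{-sA}x-x|\le rs^{3/8}$. Now apply Lemma 1.

(b) The bound in $H$ follows from Itô's formula and monotonicity. For the bound in $E$, use (5) with $\gamma=3/8$. By the Itô isometry, the difference of the stochastic convolutions has squared $L^2(\mathbf P;E)$ norm at most $C_R|x-y|^2\int_0^ts^{-3/4}ds$.

(c) By (A2) and Lemma 1, there is $K$ such that $[\mathcal M]_{\alpha;W^{1,2}}\le K$ on $[0,t]$ with probability at least $1-\eta$. On this event, (7) controls $\mathcal I\mathcal M$, and $u=X-\mathcal I\mathcal M$ is bounded in $E$ and solves $u'+Au=f-B_R(X)$.

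If $B_R(X)$ is bounded in $H_{-\gamma}$ on $[t',t]$, with $0\le\gamma\le1/2$, then $u$ is bounded in $H_s$ on $[t'',t]$ for all $s<1-\gamma$ and $t''>t'$. Use this and (4) three times:

* With $\gamma=1/2$, it bounds $X$ in $H_{15/32}$ on $[t/8,t]$.
* With $\gamma=5/16$, it bounds $X$ in $H_{5/8}$ on $[t/4,t]$.
* With $\gamma=0$, it bounds $u$ in $H_{9/10}\subset C^{1/4}(\bar{\mathcal O})$ on $[t/2,t]$.

These bounds depend only on $r,t,K$. The Hölder bound in $V'$ then follows from the equation. Finally, the condition $\|X\|_E\le R-1$ fails with probability at most $q_r(t)$. ∎

## 3. Control of the linearized equation

We need an observability inequality on short time intervals that involves no time derivative of the coefficient. We prove it from a Carleman estimate with a time-independent weight.

**Lemma 5.** *There is $\psi\in C^\infty(\bar{\mathcal O})$, vanishing on $\partial\mathcal O$, with $c\operatorname{dist}(\cdot,\partial\mathcal O)\le\psi\le1$ for some $c>0$, and with the following property. Write $|z|_{(\sigma)}=|e^{\sigma\psi}z|$. If $\sigma\ge\sigma_0$, $\beta\in\mathbb R$, and $z\in W^{1,2}_0(\mathcal O;\mathbb C)$ solves $(i\beta-\Delta)z=g+\operatorname{div}F$ with $g,F$ square integrable, then*
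$$\sigma^3|z|_{(\sigma)}^2+\sigma|\nabla z|_{(\sigma)}^2\le C\big(|g|_{(\sigma)}^2+\sigma^2|F|_{(\sigma)}^2+\sigma^3|1_\omega z|_{(\sigma)}^2\big). \tag{11}$$
*The constants $C,\sigma_0$ do not depend on $\beta$.*

*Proof.* There is $\psi_0\in C^\infty(\bar{\mathcal O})$ that is positive in $\mathcal O$, vanishes on $\partial\mathcal O$, and has $\nabla\psi_0\ne0$ on $\bar{\mathcal O}\setminus\omega$ ([FI, Lemma 1.1], [C, Lemma 2.68]). Let $K$ bound the operator norm of its Hessian. Set
$$\psi=e^{\lambda\psi_0}-1,\qquad b=\lambda(K+1)e^{\lambda\psi_0}.$$
The matrix $\psi''+b$ is positive definite on $\bar{\mathcal O}$, and
$$(\psi''-b)\nabla\psi\cdot\nabla\psi\ge\lambda e^{\lambda\psi_0}|\nabla\psi|^2\big(\lambda|\nabla\psi_0|^2-2K-1\big).$$
Fix $\lambda$ so that the right side is positive on $\bar{\mathcal O}\setminus\omega$. Multiply $\psi$ and $b$ by the same positive constant to arrange $\psi\le1$.

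*The case $F=0$.* Here $z\in W^{2,2}$. With $y=e^{\sigma\psi}z$, we have $e^{\sigma\psi}g=Sy+Ly+i\beta y$, where
$$S=-\Delta-\sigma^2|\nabla\psi|^2,\qquad L=\sigma(2\nabla\psi\cdot\nabla+\Delta\psi).$$
Since $(Sy,y)$ is real,
$$|g|^2_{(\sigma)}\ge|Sy|^2+2\operatorname{Re}(Sy,Ly).$$
Integration by parts gives
$$\operatorname{Re}(Sy,Ly)=2\sigma\!\int\psi''\nabla y\cdot\nabla\bar y+2\sigma^3\!\int(\psi''\nabla\psi\cdot\nabla\psi)|y|^2-\frac\sigma2\!\int\Delta^2\psi\,|y|^2-\sigma\!\int_{\partial\mathcal O}\partial_n\psi\,|\partial_ny|^2,$$
$$\operatorname{Re}(Sy,by)=\int b\big(|\nabla y|^2-\sigma^2|\nabla\psi|^2|y|^2\big)-\frac12\int\Delta b\,|y|^2 .$$
The boundary contribution is nonnegative because $\partial_n\psi\le0$. Add $2\sigma$ times the second identity to the first, and use $2\sigma\operatorname{Re}(Sy,by)\le\frac12|Sy|^2+C\sigma^2\int|y|^2$. This yields
$$2\sigma\!\int(\psi''+b)\nabla y\cdot\nabla\bar y+2\sigma^3\!\int\big((\psi''-b)\nabla\psi\cdot\nabla\psi\big)|y|^2\le\tfrac12|g|^2_{(\sigma)}+C\sigma^2\!\int|y|^2 .$$
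For large $\sigma$ this implies (11).

*The general case.* Let $K_1=1+\sup|\nabla\psi|^2$. Let $z_1\in W_0^{1,2}$ solve
$$(i\beta-\Delta+K_1\sigma^2)z_1=\operatorname{div}F.$$
Testing with $e^{2\sigma\psi}\bar z_1$ and taking real parts gives $|\nabla z_1|_{(\sigma)}+\sigma|z_1|_{(\sigma)}\le C|F|_{(\sigma)}$. Now apply the first case to $z-z_1$, whose source is $g+K_1\sigma^2z_1$. ∎

Write $\|\cdot\|_{(\sigma)}$ for the corresponding weighted norm on $L^2(\mathbb R\times\mathcal O)$. By Fourier transform in time, (11) holds in these norms whenever $z\in L^2(\mathbb R;W^{1,2}_0)$ solves $(\partial_t-\Delta)z=g+\operatorname{div}F$.

**Proposition 6.** *For every $M$ there is $\sigma_1\ge1$ with the following property. Let $\sigma\ge\sigma_1$ and $T=\sigma^{-1/4}$. Let $a$ be a measurable vector field with $\sup_{t\le T}\|a(t)\|_{C^{1/4}(\bar{\mathcal O})}\le M$. Then every solution $\varphi\in C([0,T];H)\cap L^2(0,T;V)$ of*
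$$\varphi'+A\varphi=\mathsf P\big((\nabla\varphi+\nabla\varphi^{\mathsf T})a\big) \tag{12}$$
*satisfies*
$$|\varphi(T)|^2\le e^{6\sigma}\int_0^T|1_\omega\varphi|^2dt+e^{-2\sigma}|\varphi(0)|^2 .$$

*Proof.* Constants may depend on $M$. Normalize $|\varphi(0)|=1$ and put $O^2=\int_0^T|1_\omega\varphi|^2dt$. The energy estimate gives $\int_0^T\|\varphi\|^2dt\le C$, and $|\varphi(t)|\le C|\varphi(s)|$ for $s\le t$.

*Step 1: a cut-off in time.* Let $\rho(t)=\min(3t/T,\,1,\,3-3t/T)^{3\sigma}$ on $[0,T]$, and $\rho=0$ elsewhere. Distinguishing whether the minimum exceeds $1/e$, we find
$$|\rho'|\le C\sigma^{5/4}(\rho+e^{-3\sigma}). \tag{13}$$
Set $v=\rho\varphi$ and $Q=\|v\|_{(0)}+e^{-2\sigma}$. Then $v$ solves (12) with the extra source $\rho'\varphi$, and $\|\rho'\varphi\|_{(0)}\le C\sigma^{5/4}Q$. Testing with $v$ and with $Av$ gives
$$\|\nabla v\|_{(0)}\le C\sigma^{5/8}Q,\qquad\|v\|_{L^2(W^{2,2})}\le C\sigma^{5/4}Q. \tag{14}$$

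*Step 2: the vorticity.* Let $z=\operatorname{curl}v$, meaning $z_{ij}=\partial_iv_j-\partial_jv_i$. With summation over repeated indices, $\Delta v_j=\partial_iz_{ij}$.

Extend $a$ in space and mollify at scale $1/\sigma$. This gives a field $\tilde a$ satisfying, pointwise,
$$|a-\tilde a|\le C\sigma^{-1/4},\qquad|\tilde a|\le C,\qquad|\nabla\tilde a|\le C\sigma^{3/4}.$$
We have the identity
$$\tilde a_j(\partial_jv_i+\partial_iv_j)=\tilde a_jz_{ji}-2v_j\partial_i\tilde a_j+2\partial_i(\tilde a\cdot v).$$
The curl removes both the last term and the pressure. Therefore
$$(\partial_t-\Delta)z=\operatorname{curl}F+\rho'\operatorname{curl}\varphi,$$
where, pointwise, $|F|\le C(\sigma^{-1/4}|\nabla v|+|z|+\sigma^{3/4}|v|)$. Put
$$I_1=\sigma^3\|z\|_{(\sigma)}^2+\sigma\|\nabla z\|_{(\sigma)}^2,\qquad I_2=\sigma^4\|v\|_{(\sigma)}^2+\sigma^2\|\nabla v\|_{(\sigma)}^2 .$$
The bound on $F$, together with (13) and $\psi\le1$, gives
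$$\sigma^2\|F\|_{(\sigma)}^2+\|\rho'\operatorname{curl}\varphi\|_{(\sigma)}^2\le C\sigma^{-1/2}(I_1+I_2)+C\sigma^{5/2}Q^2. \tag{15}$$

*Step 3: the weighted estimates.* Let $\kappa=\kappa_0(\sigma\psi)$, where $\kappa_0$ is smooth, equals $0$ on $(-\infty,1]$, and equals $1$ on $[2,\infty)$. On the support of $1-\kappa$ we have $e^{\sigma\psi}\le e^2$. Moreover $|\nabla\kappa|\le C\sigma$ and $|\Delta\kappa|\le C\sigma^2$.

Apply the parabolic form of (11) to $\kappa z$. By (14), the contributions of the commutator $[\Delta,\kappa]z$ and of the omitted part $(1-\kappa)z$ are at most $C\sigma^7Q^2$. The term $\kappa\operatorname{curl}F$ differs from $\operatorname{curl}(\kappa F)$ by at most $C\sigma|F|$ pointwise. Using (15), we obtain
$$I_1\le C\sigma^{-1/2}(I_1+I_2)+C\sigma^7Q^2+C\sigma^3e^{2\sigma}\|1_\omega z\|_{(0)}^2 .$$
Now apply (11), with $\beta=0$, to $\Delta v_j=\partial_iz_{ij}$ at almost every time, taking the right side as an $L^2$ source. This gives
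$$I_2\le CI_1+C\sigma^4e^{2\sigma}\|1_\omega v\|^2_{(0)} .$$
Interpolation on $\omega$ and (14) give $\|v\|^2_{L^2(W^{1,2}(\omega))}\le C\sigma^{5/4}OQ$. For large $\sigma$ we absorb the terms with factor $\sigma^{-1/2}$ and conclude that
$$\|v\|_{(\sigma)}\le C\sigma^{3/2}(Q+e^{2\sigma}O). \tag{16}$$

*Step 4: removing the loss.* Split $\mathcal O$ according to whether $\psi\le\sigma^{-3/4}$. Use Hardy's inequality on that set, and the weight on its complement. By (14) and (16),
$$\|v\|_{(0)}\le C\sigma^{-3/4}\|\nabla v\|_{(0)}+e^{-\sigma^{1/4}}\|v\|_{(\sigma)}\le C\sigma^{-1/8}(Q+e^{2\sigma}O).$$
Hence $\|v\|_{(0)}\le e^{-2\sigma}+e^{2\sigma}O$ for large $\sigma$. Since $\rho=1$ on $[T/3,2T/3]$, we have $|\varphi(T)|\le C\sigma^{1/8}\|v\|_{(0)}$. The result follows. ∎

For large $\ell$, define $\tau(\ell)=2(2\log\ell)^{-1/4}$.

**Corollary 7.** *Fix $R,M$, let $\ell$ be sufficiently large, and put $\tau=\tau(\ell)$. For all $a\in\mathcal K_\tau$ and $w_0\in E$ there is $h$, with $\|h\|_{L^2(0,\tau;L^2)}\le\ell^6|w_0|$, such that the solution of*
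$$w'+Aw+B(a,w)+B(w,a)=Jh,\qquad w(0)=w_0, \tag{17}$$
*satisfies $\|w(\tau)\|_E\le\ell^{-1}|w_0|$.*

*Proof.* Let $\sigma=2\log\ell$ and $T=\tau/2$. Write $w(T)=\mathcal Sw_0+\mathcal Rh$. If $\varphi$ solves (12) with coefficient $a(T-\cdot)$, then
$$(w(T),\varphi(0))=(w_0,\varphi(T))+\int_0^T\big(h(t),\chi\varphi(T-t)\big)\,dt .$$
Since $|\chi|\ge1_\omega$, Proposition 6 gives $\mathcal S\mathcal S^*\le\ell^{12}\mathcal R\mathcal R^*+\ell^{-4}$. By Lemma 2, the control $h=-\mathcal Tw_0$ has the required size, and $|w(T)|\le\ell^{-2}|w_0|$.

Put $h=0$ on $[T,\tau]$. Then (5) gives $\|w(\tau)\|_E\le CT^{-3/8}\ell^{-2}|w_0|\le\ell^{-1}|w_0|$. ∎

## 4. One coupling step

For $g:E\to[0,1]$ and $\varepsilon>0$, define
$$g^{[\varepsilon]}(x)=\inf\{g(y):\|y-x\|_E<\varepsilon\}.$$
This function is upper semicontinuous, hence Borel. With $k$ as in (8), set
$$p=360,\qquad N=20(p+8)(k+1)+p+20 .$$

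**Proposition 8.** *Fix $R,M$. For all sufficiently large $\ell$, the following holds with $\tau=\tau(\ell)$ and $\varepsilon=\ell^{-N}$. For every $x\in E$ and every Borel $g:E\to[0,1]$,*
$$(P^R_\tau g)^{[\varepsilon]}(x)\ \ge\ \mathbf E\Big[g^{[\varepsilon/\sqrt\ell]}(X^{R,x}_\tau)\,;\ X^{R,x}\in\mathcal K_\tau\Big]-\frac3\ell .$$

*Proof.* Fix $y$ with $\|y-x\|_E<\varepsilon$, and write $X=X^{R,x}$. Let $\|\cdot\|_\infty$ be the norm of $C([0,\tau];E)$. Put
$$\varrho=\ell^{-8},\qquad D=\ell^7\varepsilon,\qquad\Lambda=2\ell^{p+8},\qquad\mu=\ell^{20(p+8)} .$$
Constants below do not depend on $\ell,x,y,g$, or on the index $i$ of a net point.

*Step 1: a net and a partition of unity.* Since $\|u\|_E\le|u|_{-1/2}^{1/8}\|u\|^{7/8}$, the paths in $\mathcal K_\tau$ are uniformly $1/32$-Hölder in $E$. They are also bounded in $V$. Hence, up to an error $\varrho/8$, such a path is determined by its values at $C\varrho^{-32}$ times, projected on the eigenspaces of $A$ with eigenvalue at most $C\varrho^{-8}$.

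These eigenspaces have total dimension at most $C\varrho^{-12}$. Therefore $\mathcal K_\tau$ has a $\varrho$-net $(a_i)_{i\in\mathcal N}\subset\mathcal K_\tau$ with
$$\log\#\mathcal N\le C\varrho^{-44}\log(1/\varrho)\le\ell^p .$$
On $C([0,\tau];E)$, define
$$\pi_i(u)=\frac{e^{-\Lambda\|u-a_i\|_\infty}}{\sum_je^{-\Lambda\|u-a_j\|_\infty}} .$$
These functions sum to one, and
$$\pi_i(u')\ge e^{-2\Lambda\|u-u'\|_\infty}\pi_i(u). \tag{18}$$
If $u\in\mathcal K_\tau$, the denominator is at least $e^{-\Lambda\varrho}$. Thus
$$\sum_{i:\,\|u-a_i\|_\infty>2\varrho}\pi_i(u)\le\#\mathcal N\,e^{-\Lambda\varrho}\le\frac1\ell,\qquad u\in\mathcal K_\tau . \tag{19}$$

*Step 2: one adapted process for each net point.* Apply Corollary 7 to $a_i$ and $w_0=y-x$. Let $h_i$ be the control and $w_i$ the solution of (17). Both are deterministic.

Let $\Pi_D$ be the radial retraction onto the ball of radius $D$ in $L^2$. For each $i$, using the same $W$, solve
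$$\begin{aligned}
dY^i+(AY^i+B_R(Y^i))\,dt&=f\,dt+\Phi(Y^i)(dW+v^i\,dt),&Y^i_0&=y,\\
d\xi^i+\mu\xi^i\,dt&=(G(Y^i)-G(X))\,dW-h_i\,dt,&\xi^i_0&=0,
\end{aligned}$$
where $v^i=-\mu T_\mu(Y^i)\Pi_D\xi^i$. The feedback is bounded and Lipschitz in $(Y^i,\xi^i)$. The system therefore has a unique adapted solution, as in Section 2.3, and $Y^i$ is continuous in $E$. By (8),
$$|v^i|_U\le\mu^{k+1}D=\ell^{-p-13}.$$
Set
$$\mathcal E_i=\exp\Big(-\int_0^\tau(v^i,dW)-\frac12\int_0^\tau|v^i|_U^2\,dt\Big).$$
By Girsanov's theorem and uniqueness in law, $Y^i$ under $\mathcal E_i\,d\mathbf P$ has the law of $X^{R,y}$. Consequently,
$$P^R_\tau g(y)=\sum_i\mathbf E\big[g(X^{R,y}_\tau)\,\pi_i(X^{R,y})\big]=\sum_i\mathbf E\big[\mathcal E_i\,g(Y^i_\tau)\,\pi_i(Y^i)\big]. \tag{20}$$

*Step 3: an event that is good for all $i$.* Define
$$\varsigma_i=\tau\wedge\inf\{t:\|Y^i_t-X_t\|_E\ge D\},\qquad\mathcal M^i_t=\int_0^{t\wedge\varsigma_i}\big(G(Y^i)-G(X)\big)\,dW .$$
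The integrand of $\mathcal M^i$ has Hilbert–Schmidt norm at most $CD$. Let $\mathcal G$ be the event that, for every $i\in\mathcal N$,
$$[\mathcal M^i]_\alpha\le\ell^pD\qquad\text{and}\qquad\int_0^\tau(v^i,dW)\le\ell^{-13}.$$
Lemma 1, the exponential martingale inequality and a union bound give
$$\mathbf P(\mathcal G^c)\le C\exp(\ell^p-c\ell^{2p})\le1/\ell .$$

*Step 4: on $\mathcal G$, every $Y^i$ stays close to $X$.* The argument is now pathwise. On $[0,\varsigma_i]$, the process $\xi^i$ is the function $\xi$ of Lemma 3 for
$$\zeta=\mathcal M^i-\int_0^\cdot h_i\,ds,\qquad[\zeta]_\alpha\le2\ell^pD .$$
Since $\mu^{-1/20}\ell^pD=\varepsilon/\ell$, that lemma gives $|\xi^i|\le C\varepsilon/\ell<D$. So the retraction is inactive, and $v^i$ is the function $v$ of Lemma 3. Hence $w=Y^i-X$ satisfies, on $[0,\varsigma_i]$,
$$w(t)=e^{-tA}w_0+\int_0^te^{-(t-s)A}\big(Jh_i-B_R(Y^i)+B_R(X)\big)ds+\Gamma(t),\qquad\|\Gamma(t)\|_E\le C\varepsilon/\ell. \tag{21}$$
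The term containing $h_i$ has $E$ norm at most $C\ell^6\varepsilon$, because $s^{-3/8}$ is square integrable. By (5),
$$\sup_{[0,\varsigma_i]}\|w\|_E\le C\ell^6\varepsilon<D .$$
Therefore $\varsigma_i=\tau$ and $\|Y^i-X\|_\infty\le D$. By (18) and the choice of $N$,
$$\mathcal E_i\,\pi_i(Y^i)\ge e^{-2\ell^{-13}-2\Lambda D}\pi_i(X)\ge(1-1/\ell)\,\pi_i(X)\qquad\text{on }\mathcal G. \tag{22}$$

*Step 5: contraction for nearby net points.* Suppose that $\mathcal G$ occurs, $X\in\mathcal K_\tau$, and $\|X-a_i\|_\infty\le2\varrho$. Then $X$ and $Y^i$ stay in $E_R$, where $B_R=B$. Since $D\le\varrho$, (4) gives
$$\big|B_R(Y^i)-B_R(X)-B(a_i,w)-B(w,a_i)\big|_{-1/2}\le C(\varrho+D)D\le C\varepsilon/\ell .$$
Subtract the mild form of (17) from (21) and apply (5). This gives $\|w-w_i\|_\infty\le C\varepsilon/\ell$. By Corollary 7,
$$\|Y^i_\tau-X_\tau\|_E\le C\varepsilon/\ell<\varepsilon/\sqrt\ell .$$
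In particular, $g(Y^i_\tau)\ge g^{[\varepsilon/\sqrt\ell]}(X_\tau)$.

*Step 6: conclusion.* The integrands in (20) are nonnegative, so we may restrict the $i$-th expectation to the event of Step 5. Using (22) and then (19), we obtain
$$P^R_\tau g(y)\ge(1-1/\ell)^2\,\mathbf E\Big[g^{[\varepsilon/\sqrt\ell]}(X_\tau)\,;\ \mathcal G\cap\{X\in\mathcal K_\tau\}\Big].$$
Use $\mathbf P(\mathcal G^c)\le1/\ell$ and take the infimum over $y$. ∎

## 5. Estimates uniform in the truncation

**Proposition 9.** *For all $t,r,\eta>0$ there is $\delta>0$ such that*
$$\|P^m_t(x)-P^m_t(y)\|_{TV}\le\eta$$
*whenever $m\ge r+4$, $x\in E_r$, $y\in H$ and $|x-y|\le\delta$.*

*Proof.* The left side is nonincreasing in $t$. We may therefore assume that $t\le1$ and $q_r(t)\le\eta$. It suffices to obtain a bound by a fixed multiple of $\eta$.

*Step 1: iteration at the level $R=r+2$.* Let $x,y\in E_r$, and write $X=X^{R,x}$. Choose $M$ by Lemma 4(c). For large $\ell_0$, define
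$$\ell_{j+1}=\ell_j^{1+1/(2N)},\qquad\varepsilon_j=\ell_j^{-N},\qquad t_0=t/2,\qquad t_{j+1}=t_j+\tau(\ell_j).$$
Then $\varepsilon_{j+1}=\varepsilon_j/\sqrt{\ell_j}$. Since $\log\ell_j$ grows geometrically, we can fix $\ell_0$ so large that Proposition 8 applies to every $\ell_j$, and
$$\sum_j\tau(\ell_j)\le t/2,\qquad\sum_j3/\ell_j\le\eta .$$

Let $g:H\to[0,1]$ be Lipschitz, and put $g_j=(P^R_{t-t_j}g)^{[\varepsilon_j]}$. Let $\mathcal A_j$ be the event that $X_{t_i+\cdot}\in\mathcal K_{\tau(\ell_i)}$ for all $i<j$. This event is determined by time $t_j$, and $\mathbf P(\mathcal A_j)\ge1-2\eta$ by Lemma 4(c). Proposition 8 and the Markov property give
$$\mathbf E[g_j(X_{t_j});\mathcal A_j]\ge\mathbf E[g_{j+1}(X_{t_{j+1}});\mathcal A_{j+1}]-3/\ell_j .$$
By Lemma 4(b), $g_j\ge P^R_{t-t_j}g-C_R\operatorname{Lip}(g)\,\varepsilon_j$. Summing over $j$ and letting $j\to\infty$, we get
$$\mathbf E\,g_0(X_{t_0})\ge P^R_tg(x)-3\eta .$$
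On the other hand, the definition of $g_0$ gives
$$P^R_tg(y)\ge\mathbf E\,g_0(X_{t_0})-\mathbf P\big(\|X^{R,y}_{t_0}-X_{t_0}\|_E\ge\varepsilon_0\big).$$
By Lemma 4(b), the last probability is at most $\eta$ if $|x-y|\le\delta$, for some $\delta$ independent of $g,x,y$. Lipschitz functions with values in $[0,1]$ determine the total variation distance. Hence $\|P^R_t(x)-P^R_t(y)\|_{TV}\le4\eta$.

*Step 2: all levels $m$.* For $x\in E_r$ and $m\ge R$, the processes $X^{m,x}$ and $X^{R,x}$ agree on $[0,t]$ with probability at least $1-q_r(t)$. Thus $\|P^m_t(x)-P^m_t(y)\|_{TV}\le6\eta$. This proves the proposition when both $x$ and $y$ lie in $E_r$, and in that case $m\ge r+2$ suffices.

*Step 3: general $y\in H$.* Let $X=X^{m,x}$, $Y=X^{m,y}$ and $w=Y-X$. Let $\varsigma$ be the first time at which $\|X\|_E$ reaches $r+1$. We have
$$\langle B_m(Y)-B_m(X),w\rangle=\vartheta_m(Y)\langle B(w,X),w\rangle+\big(\vartheta_m(Y)-\vartheta_m(X)\big)\langle B(X),w\rangle .$$
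The function $\vartheta_m$ is $2$-Lipschitz on $E$. Before time $\varsigma$, the modulus of this expression is therefore at most
$$C_r\|w\|_E\|w\|\le\tfrac12\|w\|^2+C_r|w|^2 .$$
Itô's formula and Gronwall's lemma give $\mathbf E\int_0^{t\wedge\varsigma}\|w\|^2ds\le C_r|x-y|^2$, uniformly in $m$. So there is a deterministic $s\le t/2$ with
$$\mathbf E\big[\|w_s\|^2;\varsigma>s\big]\le2C_r|x-y|^2/t .$$

Let $\delta_1$ be given by the case already proved, for the parameters $(t/2,r+2,\eta)$. Suppose $|x-y|$ is small enough in terms of $t,r,\eta$. Then, with probability at least $1-2\eta$, both $X_s$ and $Y_s$ lie in $E_{r+2}$ and $|w_s|\le\delta_1$. Hence
$$\|P^m_t(x)-P^m_t(y)\|_{TV}\le\mathbf E\|P^m_{t-s}(X_s)-P^m_{t-s}(Y_s)\|_{TV}\le3\eta .\qquad∎$$

The energy estimate controls the $V$ norm only on average in time. Proposition 9 upgrades this to each fixed time.

**Lemma 10.** *For every $x\in H$ and $t>0$,*
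$$\lim_{K\to\infty}\limsup_{m\to\infty}\mathbf P(\|X^{m,x}_t\|>K)=0 .$$

*Proof.* Fix $\eta>0$. By (9), there are $r$ and times $s_m\le t/2$ such that $\mathbf P(X^{m,x}_{s_m}\notin E_r)\le\eta$ for all $m$.

By Lemma 4(a) and Proposition 9, there is $s_0\in(0,1]$ such that
$$\|P^m_{t'+s}(z)-P^m_{t'}(z)\|_{TV}\le\mathbf E\|P^m_{t'}(X^{m,z}_s)-P^m_{t'}(z)\|_{TV}\le2\eta$$
for all $z\in E_r$, $s\le s_0$, $t'\ge t/2$ and $m\ge r+4$. Average over $s\in[0,s_0]$ and use (9):
$$\mathbf P(\|X^{m,z}_{t'}\|>K)\le2\eta+\frac{C(1+r^2)}{s_0K^2}.$$
Take $t'=t-s_m$ and apply the Markov property at time $s_m$. ∎

## 6. Proof of (i) and (ii)

**Limit points are solutions.** This is the usual compactness argument [FG]. We have $|B_m(u)|_{-3/2}\le C|u|^2$. By (9) and Lemma 1, for each fixed $x$ the processes $X^{m,x}$ are bounded in probability in
$$L^\infty(0,T;H)\cap L^2(0,T;V)\cap C^\alpha([0,T];H_{-3/2}).$$
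This space embeds compactly in $C([0,T];V')\cap L^2(0,T;E)$. Hence $(\mathbb P^m_x)_m$ is tight on $\Omega$.

If $u_m\to u$ in $L^2(0,T;E)$ as $m\to\infty$, then the retractions of $u_m$ onto $E_m$ also converge to $u$. By (4), $B_m(u_m)\to B(u)$ in $L^1(0,T;V')$. The moment bounds in (9) give uniform integrability. The martingale identities for (2) and for its compensated square therefore pass to the limit.

Thus every limit point is a martingale solution. By lower semicontinuity, it satisfies (3) and (9).

**One subsequence works for all $x\in E$.** Choose $m_j\to\infty$ such that $\mathbb P^{m_j}_x$ converges for every $x$ in a countable dense subset of $E$. Consider functionals
$$\Psi=\Psi_0(X_{t_1},\dots,X_{t_l}),\qquad0<t_1<\dots<t_l,$$
where $\Psi_0:(V')^l\to[0,1]$ is continuous. They form a multiplicative class that generates the Borel $\sigma$-field of $\Omega$.

Let $u_m(x)=\mathbb E^m_x\Psi$. By the Markov property, $u_m$ is the image under $P^m_{t_1}$ of a function with values in $[0,1]$. By Proposition 9, the functions $u_m$, $m\ge r+4$, are equicontinuous on the compact set $E_r\subset H$. So $u_{m_j}$ converges uniformly on each $E_r$ to a continuous function. Together with tightness, this shows that $\mathbb P^{m_j}_x$ converges for every $x\in E$.

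**Definition of the family.** For $x\in H$, let $L(x)$ be the nonempty compact set of limit points of $(\mathbb P^{m_j}_x)_j$. A closed set $\mathcal C$ of probability measures meets $L(x)$ if and only if
$$\liminf_j\operatorname{dist}(\mathbb P^{m_j}_x,\mathcal C)=0.$$
This is a Borel condition on $x$. The Kuratowski–Ryll-Nardzewski theorem gives a Borel selection $\mathbb P_x\in L(x)$. For $x\in E$, the set $L(x)$ is a single point.

Closed balls of $V$ are closed in $V'$. Lemma 10 and the portmanteau theorem therefore give $\mathbb P_x(X_t\in V)=1$ for every $t>0$.

**The Markov property.** The case $t=0$ is trivial, so let $t>0$. Take $\Psi$ as above and put $u(z)=\mathbb E_z\Psi$. Let $\Xi$ be a continuous $[0,1]$-valued function of finitely many coordinates $X_s\in V'$ with $s\le t$. For the truncated equation,
$$\mathbb E^m_x[\Xi\,\Psi(X_{t+\cdot})]=\mathbb E^m_x[\Xi\,u_m(X_t)]. \tag{23}$$
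Pass to a subsequence of $(m_j)$ along which $\mathbb P^m_x\to\mathbb P_x$. The left side converges to its counterpart under $\mathbb P_x$.

For the right side, fix $\eta>0$. By Lemma 10, there is $r$ such that $X_t\notin E_r$ has probability at most $\eta$, both under $\mathbb P_x$ and under $\mathbb P^m_x$ for large $m$. On $E_r$ the topologies of $H$ and $V'$ coincide. Hence $u|_{E_r}$ extends to a continuous function $\tilde u:V'\to[0,1]$.

Since $u_m\to u$ uniformly on $E_r$, comparison with $\tilde u$ gives
$$\limsup_m\big|\mathbb E^m_x[\Xi\,u_m(X_t)]-\mathbb E_x[\Xi\,u(X_t)]\big|\le2\eta .$$
So (23) passes to the limit. The monotone class theorem completes the proof of (i).

**Continuity in the initial datum.** Let $x\in E_r$ and $y\in H$. Along a subsequence of $(m_j)$ that defines $\mathbb P_y$, we also have $\mathbb P^m_x\to\mathbb P_x$. Total variation is lower semicontinuous under weak convergence. Proposition 9 therefore gives the first assertion of (ii).

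**Continuity in time.** The paths are weakly continuous in $H$. Together with (3) and (9), this gives $\mathbb E_x|X_s-x|^2\to0$ as $s\to0$. For $x\in E$ and $t>0$, it follows that
$$\|P_{t+s}(x)-P_t(x)\|_{TV}\le\mathbb E_x\|P_t(X_s)-P_t(x)\|_{TV}\longrightarrow0 .$$
For $x\in H$, we have $X_t\in E$ almost surely. Dominated convergence then gives
$$\sup_{t'\ge2t}\|P_{t'+s}(x)-P_{t'}(x)\|_{TV}\le\mathbb E_x\|P_{t+s}(X_t)-P_t(X_t)\|_{TV}\longrightarrow0 .$$
This proves (ii). ∎

## 7. Proof of (iii) and of the corollary

**Lemma 11.** *Let $f$ be as in (iii), and let $\rho,\delta>0$. For every sufficiently large $T$ there is $c>0$ such that $\mathbb P_x(|X_T|\le\delta)\ge c$ whenever $|x|\le\rho$.*

*Proof.* Take any $T>0$ with $e^{-\lambda_1T/2}\rho\le\delta/2$, and let $\epsilon>0$ be small. The hypothesis on $f$ puts it in the closure of the range of $J$. Choose $h_0\in L^2$ with $|f-Jh_0|\le\epsilon$. For $m\ge1$ and $\mu\ge2$, solve
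$$\begin{aligned}
dY+(AY+B_m(Y))\,dt&=f\,dt+\Phi(Y)(dW+v\,dt),&Y_0&=x,\\
d\xi+\mu\xi\,dt&=G(Y)\,dW+h_0\,dt,&\xi_0&=0,
\end{aligned}$$
with $v=-\mu T_\mu(Y)\Pi_1\xi$.

Let $\zeta(t)=\int_0^tG(Y)\,dW+th_0$. By Lemma 1, there is $K$, independent of $m,\mu,x$, such that $[\zeta]_\alpha\le K$ on $[0,T]$ with probability at least $1/2$. Fix $\mu$ large. On this event, Lemma 3 shows that the retraction is inactive and that $\sup\|\Gamma\|_E\le\epsilon$. Then
$$Z(t)=\Gamma(t)+\int_0^te^{-(t-s)A}(f-Jh_0)\,ds$$
satisfies $\sup_{[0,T]}\|Z\|_E\le C\epsilon$.

The difference $u=Y-Z$ solves $u'+Au+B_m(Y)=0$. Since $\langle B(Y,u),u\rangle=0$, for small $\epsilon$ we have
$$\tfrac12\tfrac d{dt}|u|^2+\|u\|^2\le|\langle B(Y,Z),u\rangle|\le C\epsilon(\|u\|+\epsilon)\|u\|\le\tfrac12\|u\|^2+C\epsilon^4 .$$
Hence $|Y_T|\le\delta/2+C\epsilon\le\delta$, provided $\epsilon$ was chosen small enough.

Let $\mathcal E$ be the Girsanov density associated with $v$, as in Section 4. Since $|v|_U\le\mu^{k+1}$, we have $\mathbf E\,\mathcal E^{-1}\le\exp(T\mu^{2k+2})$. The Cauchy–Schwarz inequality gives
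$$\tfrac14\le\mathbf P(|Y_T|\le\delta)^2\le\exp(T\mu^{2k+2})\;\mathbb P^m_x(|X_T|\le\delta).$$
This bound is uniform in $m$ and in $|x|\le\rho$. The set $\{|X_T|\le\delta\}$ is closed in $\Omega$, so the bound passes to $\mathbb P_x$. ∎

**Proof of (iii).** We use the argument of Hairer and Mattingly for Harris' theorem [HM2].

By (ii) at $x=0$, there is $\delta>0$ such that $\|P_1(y)-P_1(y')\|_{TV}\le1/2$ whenever $|y|,|y'|\le\delta$. Apply Lemma 11 with this $\delta$ and with $\rho^2=8K_0$. Put $T_1=T+1$ and $c_1=c^2/2$, taking $T$ so large that $e^{-\lambda_1T_1}\le1/4$. Then
$$\|P_{T_1}(x)-P_{T_1}(y)\|_{TV}\le1-c_1\qquad\text{for }|x|^2,|y|^2\le8K_0 .$$

Put $\beta=c_1/(2K_0)$ and $S=|x|^2+|y|^2$, and define $\mathsf d(x,y)=(2+\beta S)1_{x\ne y}$. For $x\ne y$, let $(X',Y')$ be a maximal coupling of $P_{T_1}(x)$ and $P_{T_1}(y)$. By (9),
$$\mathbf E\,\mathsf d(X',Y')\le2\|P_{T_1}(x)-P_{T_1}(y)\|_{TV}+\beta S/4+c_1 .$$
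There are two cases:

* If $S\le8K_0$, the right side is at most $(1-c_1/2)\,\mathsf d(x,y)$.
* If $S>8K_0$, then $\beta S>4c_1$, and the right side is at most $2+\beta S/2\le\frac{1+c_1}{1+2c_1}\,\mathsf d(x,y)$.

So $P_{T_1}$ contracts the $\mathsf d$-Lipschitz seminorm of bounded Borel functions by a fixed factor less than one. Iterating gives
$$\|P_t(x)-P_t(y)\|_{TV}\le Ce^{-ct}(1+|x|^2+|y|^2)$$
for some $C,c>0$.

Integrate in $y$ against $P_s(x)$ and use (9). This shows that $P_t(x)$ is Cauchy in total variation as $t\to\infty$, and that it converges at the stated rate. The limit $\nu$ does not depend on $x$ and is invariant. By dominated convergence, it is the only invariant probability measure.

Finally, the first bound in (9) gives $\int|x|^2\,d\nu\le K_0$. Integrating the second bound against $\nu$ gives $\int\|x\|^2\,d\nu<\infty$. ∎

**Proof of the corollary.** For $n=2$, equation (1) has pathwise unique solutions $X^x$, and $X^y_t\to X^x_t$ in $H$, in probability, as $y\to x$ in $H$; see [LiR, Section 5.1]. By the Yamada–Watanabe theorem, $\mathbb P_x$ is the law of $X^x$. By (i), $X^x_t\in V$ almost surely for $t>0$. Hence (ii) gives
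$$\|P_{2t}(y)-P_{2t}(x)\|_{TV}\le\mathbf E\|P_t(X^y_t)-P_t(X^x_t)\|_{TV}\longrightarrow0\qquad\text{as }y\to x.\qquad∎$$
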